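\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\Gm{{\mathbb G}_m}
\def\PP{{\bf P}}
\def\AA{{\bf A}}
\def\I{{\mathcal I}}
\def\tG{\widetilde{G}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Chow rings of almost all semisimple groups]
{Integral equivariant Chow rings of almost all semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
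\maketitle

\section{Introduction}
We prove in this paper that the Chow ring $A^*_G$ of the classifying space
of a complex semisimple group $G$ almost always depends on the ground
field, and almost never satisfies the K\"unneth formula. Consider the maps
$$
A^*_G \rightarrow A^*_{G_F}
\qquad \mbox{and} \qquad
A^*_G \otimes A^*_G \rightarrow A^*_{G \times G},
$$
where $F$ is an extension field of $\C$. Among the semisimple groups of
rank $n$, take those for which the first map fails to be surjective for
some finitely generated $F$, and the second map is not surjective either.
Their proportion tends to $1$ as $n \rightarrow \infty$
(Theorem \ref{t.almost}).

Both maps are isomorphisms after tensoring with $\Q$. This reflects the
Riemann--Roch theorem of Edidin and Graham \cite{EGRR}, which identifies
$\prod_i (A^i_G)_\Q$ with the completion of the representation ring
$R(G)_\Q$: the ring $R(G)$ does not change under field extension, and takes
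products to tensor products. Our theorem says that integrally the two
theories part ways for almost every semisimple group. For such a group the
motive of $BG$ is not mixed Tate. Over suitable fields a single Chow group
$A^i_{G_F}$ is arbitrarily large, while the corresponding graded piece of
$K$-theory stays finitely generated (Corollary \ref{c.large}).

The proof rests on an elementary criterion, valid for semisimple groups of
every type (Theorem \ref{t.quadric}). An element of prime order $p$ in
$\pi_1(G)$ determines a finite configuration of points in an affine space
over $\F_p$. If $A^*_G$ is independent of the field, then the quadrics
through these points must be spanned by quadrics of the special form
$f_1f_2-f_3f_4+f_5$, with the $f_i$ affine. A random configuration of the
right size lies on many quadrics and on none of this form.

Most semisimple groups of large rank are central quotients of powers of
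$SL_2$, but the phenomenon is not special to that type. For an arbitrary
simply connected group with enough simple factors whose centers have order
divisible by $p$, it holds for almost all quotients by central
$p$-torsion subgroups of a given large corank (Theorem \ref{t.random}).

Totaro discovered that the Chow ring of a classifying space can depend on
the field \cite{TotMot}. His examples are the finite groups of Saltman
\cite{Sal} and Bogomolov \cite{Bog}, whose fields of invariants have
non-zero unramified Brauer group. That argument does not apply directly to
a connected group, for which the unramified Brauer group is zero
\cite{Bog}; unramified cohomology of degree $3$ also vanishes for large
classes of connected groups (see \cite{Baek}). We apply it instead to a
disconnected centralizer in $G$. The principle that $A^*_G$ controls the
Chow rings of centralizers comes from Lannes theory, and was established
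for elementary abelian subgroups by Hemminger \cite{Hem}. We give a direct
proof of the form we need, adapting an argument of Duflot \cite{Duf} and
Broto--Henn \cite{BH}. The centralizers we use are those of the almost
commuting pairs of Borel, Friedman and Morgan \cite{BFM}.

The results stop short of two harder questions. We do not decide whether
the fields of invariants of these groups are stably rational, or whether
their Chow rings over $\C$ are finitely generated. The criterion also says
nothing about simple groups such as $PGL_n$.

\subsection{Contents}
Section \ref{s.fixed} shows that K\"unneth formulas modulo $p$ pass to fixed
loci, and hence to centralizers. Section \ref{s.brauer} obstructs these
formulas for central extensions of elementary abelian groups. In Section
\ref{s.quadrics} we find such extensions inside semisimple groups, prove the
criterion, and give an example of rank $21$. Section \ref{s.almost} shows
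that the criterion applies to almost all groups.

\subsection{Conventions and notation}
Varieties and linear algebraic groups are defined over $\C$. Varieties need
not be connected, but semisimple groups are. The letter $p$ denotes a prime,
and we fix an identification of $\F_p$ with $\mu_p \subset \C^*$.

\medskip

{\bf Equivariant Chow groups.}
We use the equivariant Chow groups $CH^*_G(Y)$ of \cite{EIT} and
\cite{TotChow}, graded by codimension. We put $Ch^*_G(Y)=CH^*_G(Y)/p$ and
$A^*_G=CH^*_G(pt)$.

\medskip

{\bf K\"unneth cokernels.}
A {\it test scheme} is either a smooth variety or the spectrum of an
extension field of $\C$. Groups act trivially on test schemes. For a smooth
$G$-variety $Y$ and a test scheme $X$, set
$$
Q_G(Y,X)=\coker\big(Ch^*_G(Y)\otimes Ch^*(X)\rightarrow Ch^*_G(Y\times X)\big).
$$
This is a non-negatively graded module over $Ch^*_G(Y)$. We drop the
subscript when $G$ is trivial, and write $Q_G(X)$ for $Q_G(pt,X)$. Thus
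$Q_G(\Spec F)$ is the cokernel of $A^*_G/p\rightarrow A^*_{G_F}/p$. Let
$Q_{G,G}$ denote the cokernel of
$(A^*_G\otimes A^*_G)/p\rightarrow A^*_{G\times G}/p$.

The basic properties of equivariant Chow groups give the following rules.
If $Y'\subset Y$ is invariant and open, then $Q_G(Y',X)$ is a quotient of
$Q_G(Y,X)$. If $V$ is a representation, then $Q_G(V,X)=Q_G(X)$. If
$H\subset G$, then $Q_G(G/H,X)=Q_H(X)$. If $Y\rightarrow Y/G$ is a principal
bundle, then $Q_G(Y,X)=Q(Y/G,X)$.

\medskip

{\bf Brauer groups.}
We use these standard facts, for which see \cite{CTS}. The Brauer group of a
regular integral scheme injects into that of its function field. A class on
the function field of a smooth variety extends to the variety if it is
unramified along every prime divisor. For a smooth projective variety $Y$
and a field $K\supset\C$, evaluation and corestriction give a pairing
$CH_0(Y_K)\times\Br(Y)\rightarrow\Br(K)$.

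\section{Fixed points and centralizers}\label{s.fixed}
Throughout this section $X$ is a fixed test scheme. Call a diagonalizable
group $\Gamma$ a {\it $p$-toral} group if $\Gamma/\Gamma^0$ is a $p$-group.

\begin{thm}\label{t.smith}
Let a torus $T$ act on a smooth variety $Y$, and let $\Gamma\subset T$ be a
$p$-toral subgroup. If $Q(Y,X)=0$, then $Q(Y^\Gamma,X)=0$.
\end{thm}

\begin{cor}\label{c.cent}
Let $\Gamma$ be a diagonalizable $p$-toral subgroup of a linear algebraic
group $G$, with centralizer $H$. If $Q_G(X)=0$, then $Q_H(X)=0$.
\end{cor}

Both proofs use the following lemma.

\begin{lemma}\label{l.nak}
Let $\Sigma$ be a product of general linear groups, for instance a torus.

(a) If $Y$ is a smooth $\Sigma$-variety, then $Q_\Sigma(Y,X)=0$ if and only
if $Q(Y,X)=0$.

(b) If $G\subset\Sigma$, then $Q_G(X)=0$ if and only if $Q(\Sigma/G,X)=0$.
Also, $Q_{G,G}=0$ if and only if $Q(\Sigma/G,\Sigma/G)=0$.
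\end{lemma}

\begin{proof}
The Chow ring of a principal $\Sigma$-bundle is the quotient of the Chow
ring of its base by the ideal generated by the Chern classes
(\cite{Gro}, \cite[Section 14]{TotChow}). Apply this to the mixed spaces
that define the equivariant Chow groups. If $J\subset A^*_\Sigma$ is the
augmentation ideal, we get
$$
Q(Y,X)=Q_\Sigma(Y,X)/JQ_\Sigma(Y,X).
$$
The graded Nakayama lemma gives (a). The first part of (b) is the case
$Y=\Sigma/G$. For the second part, $Q(\Sigma/G,\Sigma/G)$ is in the same
way the quotient of $Q_{G,G}$ by the augmentation ideal of
$A^*_{\Sigma\times\Sigma}=A^*_\Sigma\otimes A^*_\Sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{t.smith}}
{\it Step 1. $\Gamma=\mu_p$.}
Let $i:Y'\rightarrow Y$ be the inclusion of a connected component of
$Y^\Gamma$. It is smooth and $T$-invariant. Let $e\in Ch^*_T(Y')$ be the top
Chern class of its normal bundle $N$, and put $Q=Q_T(Y',X)$. By Lemma
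\ref{l.nak} we know that $Q_T(Y,X)=0$, and we must show that $Q=0$.

If $x\in Ch^*_T(Y'\times X)$, then $i_*x$ is a sum of exterior products.
Hence so is $i^*i_*x=ex$. This shows that $eQ=0$.

Since $\Gamma$ acts trivially on $Y'$, the multiplication
$m:\Gamma\times T\rightarrow T$ induces a ring homomorphism
$$
m^*:Ch^*_T(Y'\times X)\rightarrow Ch^*_{\Gamma\times T}(Y'\times X)
=Ch^*_T(Y'\times X)[t],
$$
where $t$ is the Chern class of the standard character of $\mu_p$. It is
compatible with exterior products, so it induces a map
$m^*:Q\rightarrow Q[t]$. This map is injective, because setting $t=0$ is a
left inverse.

Decompose $N=\bigoplus N_a$ according to the weights $a\in\F_p$ of $\Gamma$.
The weight $0$ does not occur. If $N_a$ has rank $r_a$, then
$$
m^*e=\prod_{a\neq0}\ \sum_{j=0}^{r_a}c^T_j(N_a)(at)^{r_a-j}.
$$
As a polynomial in $t$ this has leading coefficient in $\F_p^*$, so it acts
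injectively on $Q[t]$. For $x\in Q$ we have $m^*(e)m^*(x)=m^*(ex)=0$. Hence
$m^*x=0$ and $x=0$.

\medskip

{\it Step 2. The general case.}
If $\Gamma$ is a non-trivial finite $p$-group, choose
$\mu_p\subset\Gamma$. Apply Step 1, and then induction to the action of the
torus $T/\mu_p$ on $Y^{\mu_p}$. In general the $p$-power torsion is dense in
$\Gamma$, so $Y^\Gamma=Y^{\Gamma[p^j]}$ for large $j$. \qed

\subsection{Proof of Corollary \ref{c.cent}}
Embed $G$ in $GL_n$ so that $\Gamma$ lies in the diagonal torus, and put
$Y=GL_n/G$. Lemma \ref{l.nak} and Theorem \ref{t.smith} give
$Q(Y^\Gamma,X)=0$. The centralizer $\Sigma$ of $\Gamma$ in $GL_n$ is a
product of general linear groups, and $\Sigma\cap G=H$. The $\Sigma$-orbit of
the base point of $Y$ is a copy of $\Sigma/H$ in the smooth variety
$Y^\Gamma$. It is open there, since
$\mathfrak{gl}_n^\Gamma\rightarrow(\mathfrak{gl}_n/\mathfrak g)^\Gamma$ is
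surjective. So $Q(\Sigma/H,X)=0$, and Lemma \ref{l.nak} gives $Q_H(X)=0$.
\qed

\section{Central extensions and Brauer classes}\label{s.brauer}
In this section $H$ is a linear algebraic group whose center $D$ is
diagonalizable, and such that $W=H/D$ is a finite elementary abelian
$p$-group. The commutator is a homomorphism
$c:\Lambda^2W\rightarrow D$. For $w\in W$, put
$$
C(w)=\{w'\in W \mid w\wedge w'\in\ker c\}.
$$

\begin{prop}\label{p.brauer}
Let $\beta:\Lambda^2W\rightarrow\F_p$ be a linear form that does not vanish
on $\ker c$.

(a) Suppose that $\beta(w\wedge w')=0$ whenever $w'\in C(w)$. Then
$Q_H(\Spec F)\neq0$ for some finitely generated extension $F$ of $\C$.

(b) Suppose that $\beta$ vanishes on $\ker c\cap\Lambda^2C(w)$ for every
$w\neq0$. If $H$ is the centralizer of a diagonalizable $p$-toral subgroup
of a linear algebraic group $G$, then $Q_{G,G}\neq0$.
\end{prop}

The hypothesis of (b) implies that of (a), since $w\in C(w)$. For finite
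groups, (a) follows from Bogomolov's description of the unramified Brauer
group \cite{Bog} and Totaro's version \cite{TotMot} of the argument of Bloch
and Srinivas \cite{BS}. We recall the proof, since (b) depends on the choice
of a particular model.

Choose non-zero representations $V_1,\ldots,V_s$ of $H$ on which $D$ acts by
characters $\chi_1,\ldots,\chi_s$ generating the character group of $D$. The
group $W$ acts on $P=\prod\PP(V_i)$. The action is faithful: if $h\in H$ acts
by a scalar on every $V_i$, then its commutators are killed by every
$\chi_i$, so $h\in D$. Let $P^0\subset P$ be the open set where $W$ acts
freely, and put
$$
U=P^0/W,\qquad K=\C(U),\qquad K'=\C(P).
$$
Let $\overline U$ be a smooth projective compactification of $U$ whose
boundary is a union of smooth divisors.

\begin{lemma}\label{l.U}
If $X$ is a test scheme with $Q_H(X)=0$, then $Q(U,X)=0$.
\end{lemma}

\begin{proof}
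The inverse image of $P^0$ in $\prod(V_i-0)$ is an open subset of a
representation of $H$, and $H$ acts freely on it. Its quotient $U'$
therefore has $Q(U',X)=0$. The map $U'\rightarrow U$ is a principal bundle
for the torus $\Gm^s/D$, so Lemma \ref{l.nak}(a) applies.
\end{proof}

We identify $H^2(W,\C^*)$ with $\Hom(\Lambda^2W,\C^*)$ by the commutator
pairing. Let $\alpha\in\Br(K)[p]$ be the image of $\beta$ under
\begin{equation}\label{e.br}
H^2(W,\C^*)\rightarrow H^2(W,K'^*)\subset\Br(K).
\end{equation}

\begin{lemma}\label{l.alpha}
The class $\alpha$ is non-zero. Under hypothesis (a) it lies in
$\Br(\overline U)$. Under hypothesis (b) it also restricts to zero on every
boundary divisor of $\overline U$.
\end{lemma}

\begin{proof}
Since $\Div(P)$ is a permutation module, $H^1(W,\Div(P))=0$. The exact
sequence
$$
1\rightarrow\C^*\rightarrow K'^*\rightarrow\Div(P)\rightarrow\Pic(P)\rightarrow0
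$$
then shows that the kernel of \eqref{e.br} consists of the obstructions to
linearizing line bundles on $P$. Up to sign, the obstruction for
${\mathcal O}(1)$ on $\PP(V_i)$ is $\chi_i\circ c$. So the kernel consists
of the forms $\chi\circ c$, for characters $\chi$ of $D$. These all vanish
on $\ker c$, and therefore $\alpha\neq0$.

Let $v$ be the valuation of a prime divisor $B\subset\overline U$. Extend it
to $K'$, let $z\in P$ be the center of the extension, and let
$I_v\subset W_v$ be the inertia and decomposition groups. We claim that
\begin{equation}\label{e.decomp}
z\in P^w\quad\Longrightarrow\quad W_v\subset C(w).
\end{equation}
Indeed, a component of $P^w$ is given by choosing an eigenvalue of a lift of
$w$ on each $V_i$. An element $w'$ multiplies these eigenvalues by
$\chi_i(c(w\wedge w'))$. So it preserves a component only if $w'\in C(w)$.
Since $W_v$ fixes the scheme-theoretic point $z$, it preserves the component
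containing $z$. This proves \eqref{e.decomp}.

If $w\in I_v$, then $w$ acts trivially on the residue field of $z$, so
$z\in P^w$. Under hypothesis (a), \eqref{e.decomp} gives
$\beta(I_v\wedge W_v)=0$. Thus the restriction of $\beta$ to $W_v$ is
inflated from $H^2(W_v/I_v,\C^*)$, and $\alpha$ is unramified at $v$.

Now assume (b), and let $B$ be a boundary divisor. Then $v$ has no center on
$U$, so $z\in P^w$ for some $w\neq0$. On $\Lambda^2C(w)$ the form $\beta$
factors through $c$, so it agrees with $\chi\circ c$ for a character $\chi$
of $D$. By \eqref{e.decomp}, $\beta$ and $\chi\circ c$ have the same
restriction to $W_v$. Hence $\alpha$ vanishes over $(K')^{W_v}$, and
therefore over the completion $K_v$. It follows that $\alpha$ vanishes over
the valuation ring of $K_v$, over its residue field $\C(B)$, and finally on
$B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.brauer}]
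Let $\Delta\subset U\times\overline U$ be the graph of the inclusion, and let
$\delta\in CH_0(\overline U_K)/p$ be its fiber over the generic point of
$U$. Pairing $\delta$ with $\alpha\in\Br(\overline U)$ gives the non-zero
class $\alpha\in\Br(K)$. Zero-cycles defined over $\C$ pair to zero. Under
hypothesis (b), so do zero-cycles supported on the boundary.

(a) Suppose that $Q_H(\Spec F)=0$ for all finitely generated $F$. By Lemma
\ref{l.U}, $Q(U,\Spec F)=0$ for all such $F$. Then every cycle on
$U\times\overline U$ is a sum of exterior products, modulo $p$ and rational
equivalence. To see this, consider a cycle on $U\times Y$, with
$Y\subset\overline U$ closed and irreducible. Its generic fiber over $Y$
agrees modulo $p$ with the class of a cycle $\xi$ on $U$. After subtracting
$\xi\times[Y]$ we are left with a class supported over a proper closed
subset of $Y$, and we conclude by induction on $\dim Y$. Applying this to
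$\Delta$ shows that $\delta$ is defined over $\C$, a contradiction.

(b) Suppose that $Q_{G,G}=0$. Embed $G$ in $GL_n$ and put $Y=GL_n/G$. By
Lemma \ref{l.nak}, Corollary \ref{c.cent} and Lemma \ref{l.U},
$$
Q(Y,X)=0\quad\Longrightarrow\quad Q(U,X)=0
$$
for every test scheme $X$. Lemma \ref{l.nak} gives $Q(Y,Y)=0$, so
$Q(U,Y)=0$. By symmetry $Q(Y,U)=0$, and so $Q(U,U)=0$. Modulo $p$, the class
of $\Delta$ is therefore a sum of exterior products and a class supported on
$U\times(\overline U-U)$. Thus $\delta$ is the sum of a class defined over
$\C$ and a class supported on the boundary. This is again a contradiction.
\end{proof}

\section{A criterion in terms of quadrics}\label{s.quadrics}
Let $G=\tG/\mu$ be semisimple, where $\tG=\prod G_i$ is a product of simply
connected simple groups and $\mu$ is a central subgroup. Fix an element
$b=(b_i)\in\mu$ of order $p$, and let $S=\{i\mid b_i\neq1\}$. For a function
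$f:S\rightarrow\F_p$, write $b^f=\prod_{i\in S}b_i^{f(i)}$. Then
$$
E=\{f:S\rightarrow\F_p\mid b^f\in\mu\}
$$
is a vector space containing the constants. It is the space of affine
functions on the affine space
$$
\AA=\{a\in E^*\mid a(1)=1\}.
$$
Evaluation gives a map $S\rightarrow\AA$, which we call the
{\it configuration} of $b$.

\begin{defn}
A {\it quadric} is a function $\AA\rightarrow\F_p$ which is a sum of
products of two elements of $E$. It is {\it small} if it can be written
$$
f_1f_2-f_3f_4+f_5,\qquad f_1,\ldots,f_5\in E.
$$
We write $E^{(2)}$ for the space of quadrics, and $\I_b\subset E^{(2)}$ for
the subspace of those vanishing on the configuration of $b$.
\end{defn}

\begin{thm}\label{t.quadric}
(a) If $\I_b$ is not spanned by the small quadrics it contains, then
$A^*_G/p\rightarrow A^*_{G_F}/p$ is not surjective for some finitely
generated extension $F$ of $\C$.

(b) If $\I_b\neq0$ and $\I_b$ contains no non-zero small quadric, then in
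addition $(A^*_G\otimes A^*_G)/p\rightarrow A^*_{G\times G}/p$ is not
surjective.
\end{thm}

We call $b$ {\it general} if it satisfies the hypothesis of (b). The theorem
will follow from Proposition \ref{p.brauer} and the next result.

\begin{prop}\label{p.cent}
There is a diagonalizable $p$-toral subgroup $\Gamma\subset G$ whose
centralizer is a central extension
$$
1\rightarrow D_1\rightarrow H\rightarrow E\oplus E\rightarrow1.
$$
The group $D_1$ is diagonalizable and contains $\F_p^S/E$, and the
commutator is
$$
c\big((f,g)\wedge(f',g')\big)=fg'-f'g\ \in\ \F_p^S/E.
$$
\end{prop}

\subsection{Proof of Proposition \ref{p.cent}}
{\it Step 1. A Levi subgroup.} This step follows \cite{BFM}. Choose a maximal
torus and simple roots of $\tG$, with fundamental weights $\omega_\alpha$.
Every element $z$ of the torus is the product of the
$\alpha^\vee(\omega_\alpha(z))$. Let $\widetilde L$ be the standard Levi
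subgroup whose simple roots are those with $\omega_\alpha(b)\neq1$, and let
$M$ be its derived group. Then $M$ is simply connected, $b$ is a central
element of $M$, and no fundamental weight of $M$ is trivial on $b$.

In every irreducible root system not of type $A$, some fundamental weight is
a root. Hence each simple factor of $M$ is a group $SL_l$. In such a factor,
$b$ is a scalar $\zeta$ of order $p$, so $p$ divides $l$. The fundamental
weights take the values $\zeta,\ldots,\zeta^{l-1}$ on it, so $l=p$. Thus
$M=SL_p^J$ for a finite set $J$. Sending a factor of $M$ to the factor of
$\tG$ containing it gives a surjection $J\rightarrow S$. We use it to regard
$\F_p^S$ as a subspace of $\F_p^J$. The components of $b$ identify the
center of $M$ with $\F_p^J$.

We claim that $\mu\cap M=E$ under this identification. A central element $z$
of $\tG$ lies in $M$ exactly when it is killed by every fundamental weight
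that kills $b$. Every non-trivial character of the center of $G_i$ is the
restriction of a minuscule fundamental weight. So the condition says that
each $z_i$ is a power of $b_i$, which proves the claim.

\medskip

{\it Step 2. An almost commuting pair.} Put $L=\widetilde L/\mu$, and let
$D_1$ be its center. Then $D_1\supset\F_p^J/E$ and $L/D_1=PGL_p^J$, and $L$
is the centralizer of the torus $D_1^0$ in $G$.

In the $j$-th factor $SL_p$ choose elements $x_j,y_j$ of $p$-power order
whose commutator is the $j$-th component of $b$. Their images in $PGL_p$
generate a subgroup $(\Z/p)^2$ which is its own centralizer. For
$f\in\F_p^J$, let $x^f$ and $y^f$ be the images in $L$ of $(x_j^{f(j)})$ and
$(y_j^{f(j)})$. They are well defined modulo $D_1$, and
\begin{equation}\label{e.comm}
[x^fy^g,\,x^{f'}y^{g'}]=fg'-f'g\ \in\ \F_p^J/E.
\end{equation}

Let $x$ and $y$ be the images of $(x_j)$ and $(y_j)$. They commute, since
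$1\in E$. So the group $\Gamma$ generated by $D_1^0$, $x$ and $y$ is
diagonalizable and $p$-toral. Its centralizer $H$ is the centralizer of $x$
and $y$ in $L$. Projecting to $PGL_p^J$, we see that each element of $H$ has
the form $dx^fy^g$ with $d\in D_1$ and $f,g\in\F_p^J$. By \eqref{e.comm},
such an element commutes with $x$ and $y$ exactly when $f,g\in E$. \qed

\subsection{Proof of Theorem \ref{t.quadric}}
The formula $fg'-f'g$ also defines a surjection
$$
\widetilde c:\Lambda^2(E\oplus E)\rightarrow E^{(2)}/E.
$$
The commutator $c$ is the composite of $\widetilde c$ with the restriction
map $E^{(2)}/E\rightarrow\F_p^S/E$. Since $\I_b\cap E=0$, the kernel of this
restriction map is identified with $\I_b$.

Choose a linear form $\varphi$ on $E^{(2)}/E$ which vanishes on the small
quadrics in $\I_b$ but not on all of $\I_b$, and put
$\beta=\varphi\circ\widetilde c$. Then $\beta$ does not vanish on $\ker c$.
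If $w\wedge w'\in\ker c$, then $\widetilde c(w\wedge w')$ is a small quadric
in $\I_b$, so $\beta(w\wedge w')=0$.

The center $D$ of $H$ is a commutative extension of a finite group by $D_1$,
so it is diagonalizable. By what we have just seen, $\beta$ descends to the
quotient $W=H/D$ of $E\oplus E$. Now (a) follows from Proposition
\ref{p.brauer}(a) and Corollary \ref{c.cent}.

For (b), let $w=(f,g)$ have non-zero image in $W$, and form $C(w)$ in
$E\oplus E$. By Proposition \ref{p.brauer}(b), it is enough to show that
$\widetilde c$ vanishes on $\ker c\cap\Lambda^2C(w)$.

Write $\overline E$ for $E$ modulo the constants. Then $E^{(2)}/E$ is
$\mathrm{Sym}^2\overline E$ if $p$ is odd, and $\Lambda^2\overline E$ if
$p=2$. The images $\bar f$ and $\bar g$ are not both zero. The group
$SL_2(\F_p)$ acts on $E\oplus E$ preserving $\widetilde c$, so we may assume
that $\bar f$ is not a multiple of $\bar g$.

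Let $(f',g')\in C(w)$. Since $\I_b$ contains no non-zero small quadric,
$\bar f\bar g'=\bar f'\bar g$ in $E^{(2)}/E$. Reducing modulo $\bar g$ shows
that $\bar g'$ lies in the span of $\bar f$ and $\bar g$. As this holds for
every element of $C(w)$,
$$
\widetilde c\big(\Lambda^2C(w)\big)\subset(fE+gE+E)/E.
$$
Every element of $fE+gE+E$ is small, so the right side meets $\I_b$ only in
$0$. This is what we needed. \qed

\subsection{Example: a group of rank 21}
Take $p=2$, and on $\F_2^6$ consider the quadric
$$
q=x_1x_2+x_3x_4+x_5x_6+x_5+x_6.
$$
It vanishes at $28$ points and is non-zero at the other $36$. No other
non-zero quadric $q'$ vanishes at these $28$ points. Otherwise the supports
of $q'$ and $q+q'$ would partition a set of $36$ points. This is impossible,
because the support of a non-zero quadric on $\F_2^6$ has either $16$ or at
least $24$ points.

The space of quadrics has dimension $22$. So among the zeros of $q$ there is
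a set $S$ of $21$ points lying on no other quadric. Restricting affine
functions to $S$ gives a subgroup $\mu\simeq(\Z/2)^7$ of the center of
$SL_2^S$. Take $b=(-1,\ldots,-1)$, so that $\I_b=\{0,q\}$. The polar form of
$q$ has rank $6$, while that of a small quadric has rank at most $4$. Hence
$b$ is general, and both parts of Theorem \ref{t.quadric} apply to
$G=SL_2^{21}/\mu$.

\section{Almost all semisimple groups}\label{s.almost}
\begin{thm}\label{t.almost}
Among the isomorphism classes of complex semisimple groups of rank $n$, the
proportion of those with both of the following properties tends to $1$ as
$n\rightarrow\infty$.

(a) There is a finitely generated extension $F$ of $\C$ for which
$A^*_G/2\rightarrow A^*_{G_F}/2$ is not surjective.

(b) The map $(A^*_G\otimes A^*_G)/2\rightarrow A^*_{G\times G}/2$ is not
surjective.
\end{thm}

The main step is a statement that is uniform in the prime and in the types
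of the simple factors.

\begin{thm}\label{t.random}
There are absolute constants $\epsilon>0$ and $k_0$ with the following
property. Let $\tG$ be a simply connected semisimple group with center $Z$.
Suppose that $N$ of its simple factors have centers of order divisible by
$p$, and let $k_0\leq k\leq3N/5$. Then all but a proportion
$\exp(-\epsilon k)$ of the subgroups $\mu\subset Z[p]$ of index $p^k$ contain
a general element. For these $\mu$, both conclusions of Theorem
\ref{t.quadric} hold for $G=\tG/\mu$.
\end{thm}

The next two subsections prove these theorems, and the last draws some
consequences.

\subsection{Proof of Theorem \ref{t.random}}
Let $h:Z[p]\rightarrow\F_p^k$ be a uniformly random linear map. Conditional
on its being surjective, its kernel is uniformly distributed among the
subgroups of index $p^k$. It therefore suffices to show that $h$ is
surjective and $\ker h$ contains a general element, outside an event whose
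probability is exponentially small in $k$.

Choose a central element of order $p$ in each of the $N$ factors. This gives
a subspace $\F_p^N\subset Z[p]$, on which $h$ is a uniformly random
$k\times N$ matrix. Put
$$
u=\lceil k/100\rceil,\qquad t=\lceil k/p+3k/200\rceil.
$$
For large $k$ we have $k+u+t\leq N$.

\medskip

{\it Step 1. The element $b$.}
The first $k+u$ columns span $\F_p^k$, except with probability at most
$p^{-u}$. Condition on these columns, and choose a basis among them. The
vectors of $\ker h$ supported on the $k$ chosen coordinates and on the $t$
coordinates following the first $k+u$ are
$$
(\ell_1(v),\ldots,\ell_k(v),v),\qquad v\in\F_p^t.
$$
Here $\ell_1,\ldots,\ell_k$ are independent, uniformly random linear forms.
Let $b$ be the vector given by $v_0=(1,\ldots,1)$, and put
$J_0=\{j\mid\ell_j(v_0)=0\}$. The space $E$ attached to $b$ is then
identified with
$$
\{v\in\F_p^t\mid\ell_j(v)=0\mbox{ for all }j\in J_0\},
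$$
and the constant function $1$ corresponds to $v_0$.

\medskip

{\it Step 2. The space $\I_b$ is non-zero.}
By Hoeffding's inequality, $\big||J_0|-k/p\big|\leq k/200$, except with
probability at most $2\exp(-k/20000)$. Assume this bound, and condition on
the values $\ell_j(v_0)$. Then
$$
k/100\ \leq\ t-|J_0|\ \leq\ k/50+1.
$$
The forms $\ell_j$ with $j\in J_0$ are independent and uniform in a space of
dimension $t-1$. They are linearly independent except with probability at
most $p^{1-k/100}$. Assume that they are, and condition on them. Then
$\dim E=t-|J_0|$. For large $k$,
$$
\dim E^{(2)}\ \geq\ \binom{\dim E-1}{2}\ >\ k+t\ \geq\ |S|,
$$
so $\I_b\neq0$.

\medskip

{\it Step 3. It contains no small quadric.}
For $j\notin J_0$, the corresponding point of the configuration is
$\ell_j(v_0)^{-1}\ell_j|_E$. Under our conditioning these points are
independent and uniform in $\AA$, and there are at least $0.495k$ of them.

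A non-zero quadric vanishes on a proportion at most $3/4$ of $\AA$ if $p=2$,
and at most $2/p$ if $p$ is odd. In each case this is at most $p^{-1/3}$.
There are at most $p^{5\dim E}\leq p^{k/10+5}$ small quadrics. So the
probability that some non-zero small quadric lies in $\I_b$ is at most
$$
p^{\,k/10+5-0.165k}=p^{\,5-0.065k}.
$$

All four exceptional probabilities decrease exponentially in $k$, uniformly
in $p$. \qed

\subsection{Proof of Theorem \ref{t.almost}}
The number of subspaces of codimension $k$ in $\F_2^n$ lies between
$2^{k(n-k)}$ and $4\cdot2^{k(n-k)}$. So the total number $g(n)$ of subspaces
is within a constant factor of $2^{n^2/4}$, and almost all of them have
$2n/5\leq k\leq3n/5$. By Theorem \ref{t.random}, almost all central
subgroups $\mu\subset SL_2^n$ contain a general element.

Two groups $SL_2^n/\mu$ and $SL_2^n/\mu'$ are isomorphic exactly when $\mu$
and $\mu'$ differ by a permutation of the coordinates. Hence at least
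$(1-o(1))g(n)/n!$ isomorphism classes have properties (a) and (b). On the
other hand, Wild \cite{Wild} proved that the number $\nu(n)$ of
$S_n$-orbits of subspaces of $\F_2^n$ satisfies
$$
\nu(n)=(1+o(1))\,g(n)/n!.
$$
So the theorem follows from the next lemma.

\begin{lemma}
The number of semisimple groups of rank $n$ whose universal cover is not
$SL_2^n$ is $o(2^{n^2/4}/n!)$.
\end{lemma}

\begin{proof}
Write the universal cover as $SL_2^a\times G'$, where $G'$ has no factor
$SL_2$ and has rank $d=n-a\geq2$. There are $2^{O(d)}$ choices of $G'$. Its
center $Z'$ has order at most $3^{d/2}$ and $2$-rank at most $d/2$.

For a prime $l$, an abelian group of order $l^j$ is generated by at least a
quarter of its $j$-tuples of elements. So an abelian group of order $l^r$
has at most $4l^{j(r-j)}$ subgroups of order $l^j$, and at most
$4(r+1)l^{r^2/4}$ subgroups in all. Taking the product over $l$, we find
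that the number of subgroups of $Z'$ is at most
$$
2^{(\log_2|Z'|)^2/4+O(d)}\ \leq\ 2^{d^2/6+O(d)}.
$$

A subgroup $\mu\subset\F_2^a\times Z'$ is determined by
$\mu_0=\mu\cap\F_2^a$, by its image $\mu_1\subset Z'$, and by a homomorphism
$\mu_1\rightarrow\F_2^a/\mu_0$. If $\mu_0$ has codimension $k$, there are at
most $2^{kd/2}$ such homomorphisms. Up to permutation there are at most
$\nu(a)=O(2^{a^2/4}/a!)$ choices of $\mu_0$ with $k\leq3a/4$. There are at
most $4(a+1)2^{3a^2/16}$ choices with $k>3a/4$. So the number of groups with
a given value of $d$ is at most
$$
2^{d^2/6+O(d)}\left(\frac{2^{a^2/4+3ad/8}}{a!}+(a+1)\,2^{3a^2/16+ad/2}\right).
$$
Since $n^2/4=a^2/4+ad/2+d^2/4$, the ratio of this to $2^{n^2/4}/n!$ is at
most
$$
2^{-nd/12+O(d\log n)}+2^{-n^2/32+O(n\log n)}.
$$
The sum of these bounds over $2\leq d\leq n$ tends to $0$.
\end{proof}

\subsection{Comparison with $K$-theory}
Let $B$ be an approximation to $BG$ computing $A^i_G$; that is, the quotient
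by $G$ of an open subset of a representation, on which $G$ acts freely and
whose complement has codimension greater than $i$. Taking structure sheaves
gives a surjection
\begin{equation}\label{e.K}
A^i_{G_F}=CH^i(B_F)\rightarrow\mathrm{gr}^iK_0(B_F)
\end{equation}
onto the graded piece of the filtration by codimension. By Riemann--Roch its
kernel is torsion \cite[Chapter 15]{Fulton}.

\begin{cor}\label{c.large}
Let $G$ satisfy the conclusion of Theorem \ref{t.quadric}(a). For $p=2$ this
is the case for almost all semisimple groups.

(a) There is an $i$ such that $A^i_{G_F}/p$ has arbitrarily large
cardinality as $F$ ranges over the extensions of $\C$. The same holds for
the kernel of \eqref{e.K}.

(b) The motive of $BG$ is not mixed Tate in the sense of \cite{TotMot}.

(c) For no embedding $G\subset GL_n$ can $GL_n/G$ be stratified by products
of affine spaces and tori.
\end{cor}

\begin{proof}
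(a) The idea of taking many independent copies of one class is from
\cite{TotMot}. By hypothesis there are an irreducible smooth variety $X$ and
a class $x\in Ch^i_G(X)$ whose restriction to $\C(X)$ does not come from
$\C$. For a set $I$, let $F_I$ be the fraction field of the tensor product
over $\C$ of copies of $\C(X)$ indexed by $I$. We obtain classes
$x_j\in A^i_{G_{F_I}}/p$ for $j\in I$, and we claim that they are linearly
independent.

A relation among them would hold over a dense open subset of a finite power
$X^r$. Suppose that $x_1$ has a non-zero coefficient. Restricting to
$X\times\{y\}$, for a general point $y\in X^{r-1}(\C)$, shows that $x$ comes
from $\C$ over a dense open subset of $X$. This is a contradiction.

The group $K_0(B_F)$ is a quotient of $R(G)$ and is killed by a power of the
augmentation ideal \cite[Section 2]{EGRR}. So the target of \eqref{e.K} is
finitely generated, which gives the second statement.

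(b) If $BG$ is mixed Tate, then its Chow groups do not change under field
extension \cite{TotMot}.

(c) Given such a stratification, the localization sequence shows that the
closures of the strata generate the Chow groups of $GL_n/G$ over every
field. Lemma \ref{l.nak} would then give $Q_G(\Spec F)=0$ for all $F$.
\end{proof}

\begin{remark}
The configuration of $b$ depends only on the $p$-torsion subgroup of $\mu$.
So Theorem \ref{t.random} applies equally to every quotient of $\tG$ by a
central subgroup whose $p$-torsion is one of the subgroups counted there.
\end{remark}

\end{document}
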